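# Attenuated and tensor tomography along general families of curves on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assylbekov and Dairbekov proved that the X-ray transform along a nontrapping family of curves without conjugate points determines functions and 1-forms up to gauge. Under the same dynamical hypotheses, we extend this to arbitrary connections and Higgs fields when the geodesic curvature of the curves has degree at most two in the velocity. We treat tensors of every order for magnetic flows, Gaussian thermostats and affine connections. A counterexample shows that some restriction on the family is necessary. For closed Anosov thermostats of degree at most one, we prove a finite degree theorem and tensor tomography of every order. No curvature or convexity assumption is used.

## 1. Introduction

Let $(M,g)$ be a smooth compact connected oriented surface. Let $X$ and $V$ be the geodesic and vertical vector fields on $SM$. A smooth family of unit-speed curves, one through each point in each direction, consists of the projected orbits of the flow $\phi_t$ of
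$$F=X+\lambda V,\qquad \lambda\in C^\infty(SM,\mathbb R)$$
[AD, Theorem 1.4]. These curves are called $\lambda$-geodesics.

Write $u=\sum u_k$ with $Vu_k=iku_k$. We say that $\deg u\le m$ if $u_k=0$ for $|k|>m$. Magnetic flows have $\deg\lambda=0$, and Gaussian thermostats have $\lambda$ linear in $v$.

When $\partial M\ne\emptyset$, we assume nontrapping and absence of conjugate points, as in [AD]:

**(H)** No half-orbit stays in $SM$. Moreover, $d\phi_t(V)\notin\operatorname{span}(F,V)$ whenever $t\neq0$ and the orbit segment between times $0$ and $t$ lies in $SM$.

These segments may touch the boundary. The boundary need not be convex, and $M$ need not be a disc. If the boundary is also strictly convex for the curves, the system is called *simple*.

Let $A$ be a 1-form and $\Phi$ a function, both smooth and $\mathbb C^{n\times n}$-valued. Put
$$\mathcal A(x,v)=A_x(v)+\Phi(x),\qquad P=F+\mathcal A.$$
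Let $\gamma:[0,T]\to M$ be a curve of the family that meets $\partial M$ exactly at its endpoints. For $\psi\in C^\infty(SM,\mathbb C^n)$ define
$$I_{\mathcal A}\psi(\gamma)=u(T),\qquad \dot u+\mathcal A(\gamma,\dot\gamma)u=\psi(\gamma,\dot\gamma),\quad u(0)=0 .$$

### Previous results

The main theorem of [AD], which extends work of Mukhometov, determines the kernel when $\mathcal A=0$ and $\deg\psi\le1$. It allows every $\lambda$, and also Finsler metrics. With attenuation, or for higher degree, the best results I know of are the following, apart from analytic, generic and perturbative ones.

- **Geodesics.** Simple surfaces are treated in [SU, PSU1, PSU2, PS1]. Unattenuated tensor tomography with nonconvex boundary is treated in [GMT].
- **Magnetic flows.** The simple case is treated in [A1, JKR].
- **Gaussian thermostats.** The results of [AZ, AR] need curvature assumptions. For $\deg\lambda\le2$, Jathar, Kar and Railo [JKR] reduce general attenuations to unitary ones. They stress that the unitary case is open for simple Gaussian thermostats. They conjecture injectivity for every nontrapping $\lambda$ with strictly convex boundary.
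- **Closed Anosov surfaces.** Tensor tomography is known in degree at most one for all $\lambda$ [DP, AD], in all degrees for $\lambda=0$ [PSU3, Gu], and in degree two for magnetic flows [A2]. Further cases need curvature assumptions [AZ, Be]. Finite degree theorems for general connections assume negative curvature [Pa, GPSU, PS2].

### New results

**Theorem A.** *Let $\partial M\neq\emptyset$, assume (H), and suppose $I_{\mathcal A}\psi=0$.*

*(a) If $\deg\lambda\le2$ and $\psi=f(x)+\alpha_x(v)$, then $f=\Phi p$ and $\alpha=dp+Ap$ for some $p\in C^\infty(M,\mathbb C^n)$ with $p|_{\partial M}=0$.*

*(b) If $\deg\lambda\le1$ and $\deg\psi\le m$, where $m\geq1$, then $\psi=Pp$ for a smooth $p$ of degree at most $m-1$ that vanishes over $\partial M$.*

*(c) Suppose instead that the curves are the affinely parametrized geodesics of any affine connection $\nabla$, that $\Phi=0$, and that $\psi$ is a symmetric $m$-tensor. Then $\psi=\operatorname{Sym}(\nabla+A)p$ for a smooth symmetric $(m-1)$-tensor $p$ that vanishes on $\partial M$. For $m=0$ this means $\psi=0$.*

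In (c), hypothesis (H) refers to the unit-speed reparametrizations.

**Corollary B.** *In case (a), and in case (c) with $\Phi=0$, parallel transport between boundary points determines $(A,\Phi)$ up to a gauge transformation $G:M\to GL(n,\mathbb C)$ with $G|_{\partial M}=\mathrm{Id}$.*

This settles the open Gaussian thermostat case of [JKR]. Unlike [AD], Theorem A restricts the family of curves. The next result shows that some restriction is unavoidable, although I do not claim that the degree bounds are optimal.

**Theorem C.** *On the Euclidean disc of radius $2$ there is a nonzero compactly supported smooth function $f$ with the following property. There are functions $\lambda$, arbitrarily small in $C^\infty$ and defining simple systems, and real constants $N$ depending on $\lambda$, such that $I_{iN}f=0$. Conjectures 1, 2 and 3 of [JKR] are therefore false for general $\lambda$, even without conjugate points.*

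**Theorem D.** *Let $M$ be closed, $\deg\lambda\le1$, and $\phi_t$ Anosov. There is $k_0=k_0(g,\lambda,A)$ such that every smooth $u$ with $\deg Pu\le m$ satisfies $\deg u\le\max(m-1,k_0)$. If $A=0$ or $n=1$, one can take $k_0=0$.*

*In particular, if $\psi$ has degree $m\ge1$ and integrates to zero over all closed orbits, then $\psi=Fu$ with $\deg u\le m-1$.*

To my knowledge, the first assertion is new even for geodesic flows.

**Method.** We use the transport twistor space of Bohr and Paternain [BP1, BP2] and its projective analogue [LM]. The main new step is that a positive strict supersolution of the Jacobi equation gives a strictly plurisubharmonic function near the boundary of this space. The $L^2$ theory of $\bar\partial$ then replaces the Pestov identity. We also show that the twistor space of an Anosov surface has holomorphically convex interior, which answers a question of Bohr, Lefeuvre and Paternain [BLP].

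### Tools from complex analysis

Besides the Newlander–Nirenberg and Koszul–Malgrange integrability theorems, we use two classical results.

**(G)** (Grauert [Gr].) A noncompact connected complex surface with a smooth exhaustion that is strictly plurisubharmonic (psh) outside a compact set is holomorphically convex. Its Remmert reduction onto a Stein space contracts its finitely many compact curves and is biholomorphic elsewhere. If it has no compact curves, it is Stein.

**(L²)** ([De, VIII.5.2 and VIII.6.1].) Let $Z$ be a complex surface with a smooth psh exhaustion and a Kähler form $\Omega$, not necessarily complete. Let $\mathcal G$ be a Hermitian holomorphic bundle with curvature at least $\Omega\otimes\mathrm{Id}$ in the sense of Nakano. For $q=1,2$, every $\bar\partial$-closed $L^2$ $\mathcal G$-valued $(2,q)$-form $a$ equals $\bar\partial b$ for some $b$ with $\|b\|\le\|a\|$.

## 2. A supersolution of the Jacobi equation

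If $\partial M\ne\emptyset$, embed $M$ in a closed surface and extend all data, preserving their degrees. In case (c), extend the affine connection.

Put $W=[V,F]=[V,X]+(V\lambda)V$. Then $F,W,V$ is a frame. Define functions $\beta,\kappa$ and an operator $\mathcal J$ by
$$[F,W]\equiv\beta W+\kappa V \pmod F,\qquad \mathcal J=F^2-\beta F+\kappa .$$

Let $\xi(t)$ be a covector transported by the flow, with $\xi(F)=0$. For every vector field $Y$ we have $\frac d{dt}\xi(Y)=\xi([F,Y])$. Hence $\eta=\xi(V)$ satisfies $\dot\eta=-\xi(W)$ and $\mathcal J\eta=0$, and all solutions along the orbit arise in this way. So absence of conjugate points means that nonzero solutions vanish at most once.

**Lemma 1.** *Assume (H), or that $M$ is closed and the flow is Anosov. Then there is a smooth $y>0$ with $\mathcal Jy<0$ near $SM$. If $\lambda$ is odd in $v$, then $y$ can be chosen even. Conversely, there are no conjugate points on any set on which such a $y$ exists.*

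*Proof.* Assume (H). Fix $z\in SM$, and let $[a,b]\ni0$ be the maximal interval on which its orbit lies in $SM$. There is a positive solution of $\mathcal J\eta=0$ on $[a,b]$. Indeed, if $a<b$, add nonzero nonnegative solutions that vanish at $a$ and at $b$.

Add a small positive multiple of a solution of $\mathcal J\eta=-1$. This gives $\eta>0$ with $\mathcal J\eta<0$ on a slightly larger interval, whose endpoints we choose outside $SM$. On a thin flow box around this segment, $\eta(t)$ satisfies the same inequalities, and both ends of the box miss $SM$.

Multiply $\eta(t)$ by a nonnegative bump function of the transversal variables. We obtain a function $y_z$, smooth near $SM$, with $y_z\ge0$ and $\mathcal Jy_z\le0$, both strictly at $z$. A finite sum of these functions is the required $y$.

In the Anosov case, $V$ is transverse to the weak stable and weak unstable bundles [AD, Lemma 4.1]. Their annihilators therefore give positive solutions
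$$\eta_\pm(z,t)=\exp\int_0^ta_\pm(\phi_\tau z)\,d\tau$$
that decay exponentially as $t\to\pm\infty$, uniformly in $z$. The functions $a_\pm$ are continuous and satisfy $Fa_\pm+a_\pm^2-\beta a_\pm+\kappa=0$. They are nowhere equal, and $\eta_-/\eta_+\to\infty$ as $t\to+\infty$. Hence $a_+<a_-$. Set
$$y_+(z)=\int_0^\infty\eta_+(\phi_{-t}z,t)\,dt,\qquad y_-(z)=\int_{-\infty}^0\eta_-(\phi_{-t}z,t)\,dt .$$
Then $Fy_\pm=a_\pm y_\pm\pm1$. So $y=y_++y_-$ is positive and $\mathcal Jy=a_+-a_-<0$.

The functions $y,Fy,F^2y$ are continuous. A partition of unity and mollification in flow boxes approximate all three uniformly, so $y$ may be taken smooth.

If $\lambda$ is odd, the flip $v\mapsto-v$ sends $F,W,V$ to $-F,-W,V$. It therefore commutes with $\mathcal J$, and we average $y$ over it.

For the converse, suppose a solution $\eta$ is positive between two zeros, and let $C=\max\eta/y$ on that interval. Then $Cy-\eta$ has an interior minimum equal to zero. At that point $\mathcal J(Cy-\eta)\ge0$, a contradiction. ∎

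In the boundary case, add thin collars to $M$ to obtain connected open domains $M\subset U\Subset U'$ with nonempty smooth boundaries. We arrange that $y$ is available near $S\overline{U'}$ and, by compactness, that $\overline{U'}$ is nontrapping. In the closed case put $U=U'=M$.

## 3. The twistor space

### 3.1 The complex structure

We consider two types of families.

- **Type I:** $\deg\lambda\le2$. Let $Z=\{(x,v)\in TU:|v|<1\}$.
- **Type II:** $\lambda$ is odd and $\deg\lambda\le3$. Let $Z$ be the quotient of this disc bundle by $v\mapsto-v$, identified with the unit disc bundle of $TU\otimes_{\mathbb C}TU$.

The same construction applies over $U'$. Let $D$ be the zero section. Write points off $D$ as $e^{-s}v$ with $|v|=1$ and $s>0$. For a function $b$ of finite degree, put $b^s=\sum e^{-ks}b_k$.

Decompose $F$ as a finite sum $\sum F_j$ with $[V,F_j]=ijF_j$, and set
$$L_1=\sum_j e^{-js}F_j,\qquad L_2=V+i\partial_s .$$
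Then $[L_1,L_2]=0$ and $L_2b^s=0$.

In isothermal coordinates, with $g=e^{2\sigma}|dz|^2$,
$$F=e^{-\sigma}\big(e^{i\theta}\partial_z+e^{-i\theta}\partial_{\bar z}+\tilde\lambda\,\partial_\theta\big),$$
where $\tilde\lambda-e^\sigma\lambda$ is linear in $v$. Put $\mu=e^{-s+i\theta}$. Then $L_2=-2i\bar\mu\partial_{\bar\mu}$ and
$$e^\sigma\mu L_1\equiv\Xi:=\partial_{\bar z}+\mu^2\partial_z+i\mu^2\tilde\lambda^s\partial_\mu\pmod{\partial_{\bar\mu}}.\tag{1}$$

In type I, the coefficients of $\Xi$ are polynomial in $\mu$. In type II we use the fibre coordinate $\nu=\mu^2$. Then $\Xi=\partial_{\bar z}+\nu\partial_z+2i\mu^3\tilde\lambda^s\partial_\nu$, whose coefficients are polynomial in $\nu$.

So $\operatorname{span}(L_1,L_2)$ extends across $D$ as an involutive bundle of rank two. It is transverse to its conjugate because $|\mu|<1$. It is therefore $T^{0,1}Z$ for a complex structure, and the fibres are holomorphic discs. In type I with $\deg\lambda\le1$, the field $\Xi$ is tangent to $D$, so $D$ is a complex curve.

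For a vector or matrix function $b$ of finite degree (odd in type II), define a $(0,1)$-form off $D$ by
$$[b](L_1)=b^s,\qquad [b](L_2)=0 .$$
Then $\bar\partial[b]=0$ and $[b]\wedge[b']=0$. Call such a $b$ **admissible** if $b_k=0$ for $k<-1$. By (1), $[b]$ is then smooth on $Z$.

For any admissible matrix function $\mathcal A$, the operator $\bar\partial_E=\bar\partial+[\mathcal A]$ makes $E=Z\times\mathbb C^n$ a holomorphic bundle, and $\bar\partial_E[b]=0$ for vector-valued $b$. We give $E$ the constant Hermitian metric.

### 3.2 The Levi form near $s=0$

**Lemma 2.** *Let $\rho_0=-\log(sy)$. For small $s$, uniformly over $\overline{U'}$, the form $i\partial\bar\partial\rho_0$ is positive and comparable to the metric in which $F,sW,sV,s\partial_s$ are orthonormal. Both $d\rho_0$ and the curvature of $E$ are bounded in this metric.*

*Proof.* Let $\mathcal V$ be the span of these four fields over the functions that are smooth up to $s=0$. It is closed under brackets, and $s\mathcal V$ is an ideal. Put $Y_1=L_1$ and $Y_2=sL_2$. Modulo $s\mathcal V$,
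$$Y_1\equiv F+isW,\qquad Y_2\equiv sV+is\partial_s .$$
So $Y_1,Y_2$ and their conjugates form a basis of $\mathcal V$ near $s=0$. Again modulo $s\mathcal V$,
$$\begin{aligned}
[\bar Y_1,Y_1]&\equiv 2is(\beta W+\kappa V)\equiv\beta(Y_1-\bar Y_1)+i\kappa(Y_2+\bar Y_2),\\
[\bar Y_2,Y_1]&\equiv2sW\equiv-i(Y_1-\bar Y_1),\\
[\bar Y_2,Y_2]&\equiv-2isV\equiv-i(Y_2+\bar Y_2).
\end{aligned}$$

The functions $Y_j\rho_0$ are smooth up to $s=0$. There, $Y_1\rho_0=a:=-Fy/y$ and $Y_2\rho_0=-i$. We use the formula
$$\partial\bar\partial\rho_0(\bar Y_j,Y_k)=\bar Y_jY_k\rho_0-[\bar Y_j,Y_k]^{0,1}\rho_0 .$$
It shows that the Levi matrix is smooth up to $s=0$, where it equals
$$\begin{pmatrix}Fa-\beta a-\kappa&-ia\\ ia&1\end{pmatrix}
=\begin{pmatrix}a^2-\mathcal Jy/y&-ia\\ ia&1\end{pmatrix}.$$
The determinant is $-\mathcal Jy/y>0$, so the matrix is positive definite.

The Chern connection of $E$ is $d+[\mathcal A]-[\mathcal A]^*$. Its connection form, evaluated on $\mathcal V$, is smooth up to $s=0$. Since $\mathcal V$ is closed under brackets, the same holds for its curvature. ∎

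### 3.3 Global convexity

In the rest of this section and in Section 4, we are in one of two cases.

- **Boundary case:** (H) holds and the family has type I or II. Let $\mathcal L$ be the trivial line bundle.
- **Closed case:** the flow is Anosov, $\deg\lambda\le1$, and we use type I. Let $\mathcal L=\mathcal O(-D)$.

In both cases the section $1$ trivializes $\mathcal L$ off $D$.

**Lemma 3.** *The surface $Z$ has a smooth psh exhaustion. It is Stein in the boundary case and holomorphically convex in the closed case.*

*The bundle $\mathcal L$ has a metric whose curvature $\Omega$ is a Kähler form, with $|1|^2=\mathrm{const}\cdot(sy)^k$ for small $s$ and some $k>0$. The curvature of $E$ is bounded with respect to $\Omega$.*

*Proof.* Fix $c_0$ such that $\rho_0$ is strictly psh on $\{\rho_0\ge c_0\}$. Set $\rho_0=-\infty$ on $D$. Let $\Lambda_0$ be a smooth convex function that vanishes on $(-\infty,c_0]$ and has slope one on $[c_0+1,\infty)$.

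We first find a metric on $\mathcal L$ with positive curvature near the compact set $Q=\{\rho_0\le c_0+2\}$ over $\overline U$.

*Step 1: the boundary case.* Work over $U'$. There are no compact complex curves. Indeed, the intersection number of such a curve with a fibre would be independent of the fibre. It would be zero for a fibre that misses the curve, and positive for a fibre that meets it.

Let $r$ be a defining function of $U'$, positive inside. Denote Levi forms by $H$. On any compact part of the disc bundle, near $r=0$, the kernel of $\partial r$ is the fibre direction. The form $H_r$ vanishes on that direction, because $r$ is constant on the holomorphic fibres. Therefore $|H_r(\xi)|\le C|\xi||\partial r(\xi)|$, and
$$H_{-\log r}(\xi)=\frac{|\partial r(\xi)|^2}{r^2}-\frac{H_r(\xi)}r\ge-\frac{C^2}4|\xi|^2.\tag{2}$$

Fix $c>c_0+2$, and let $Z_c=\{\rho_0<c\}$ over $U'$. Let $e$ be the squared fibre norm, $|\mu|^2$ or $|\nu|^2$. It is strictly subharmonic on fibres. So for large $C_2$, the function $e+C_2r^2$ is strictly psh near $\{r=0\}\cap\overline{Z_c}$. By (2), for large $C_1$ the function
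$$-\log r+C_1(e+C_2r^2)$$
is strictly psh near $r=0$, and its Levi form is bounded below on $Z_c$.

Add $\Lambda(\rho_0)$, where $\Lambda$ is convex, vanishes on $(-\infty,c_0]$, and tends to infinity at $c$. Since $\Lambda'\to\infty$ at $c$, the sum is an exhaustion of $Z_c$ that is strictly psh outside a compact set. By (G), $Z_c$ is Stein. It therefore carries a strictly psh function $\rho_1$, and we take $|1|^2=e^{-\rho_1}$.

*Step 2: the closed case.* The function $\Lambda_0(\rho_0)$ is a psh exhaustion and is strictly psh outside a compact set. So (G) applies.

The Anosov property forces $\chi(M)<0$ [Gh], and $D\cdot D=\chi(M)$. Any irreducible compact curve $C$ is homologous to $dD$, where $d>0$ is its intersection number with a fibre. Thus $C\cdot D<0$, which forces $C=D$. By (G), global holomorphic functions give local coordinates at every point off $D$.

Since $\deg\mathcal L|_D>0$, there is a metric on $\mathcal L$ whose curvature is positive on $TD$. Multiplying it by $e^{-C|\mu|^2}$, with $C$ large, makes the curvature positive near $D$. Choose finitely many $h_j\in\mathcal O(Z)$ whose differentials span the cotangent space on the rest of $Q$. Multiplying by $e^{-C'\sum|h_j|^2}$, with $C'$ large, makes the curvature positive on $Q$. Write $|1|^2=e^{-\rho_1}$ off $D$.

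*Step 3: gluing.* Let $\chi$ be a cutoff equal to $1$ on $(-\infty,c_0+1]$ and to $0$ on $[c_0+2,\infty)$. Put
$$\rho=\chi(\rho_0)\rho_1+k\Lambda_0(\rho_0).$$
For large $k$, the metric $|1|^2=e^{-\rho}$ has positive curvature $\Omega$ everywhere over $\overline U$. For small $s$ we have $\rho=k\rho_0+\mathrm{const}$. The curvature of $E$ is bounded there by Lemma 2, and elsewhere by compactness.

Finally, in the boundary case let $r$ be a defining function of $U$. By (2), the function $-\log r+\Lambda(\rho)$ is a strictly psh exhaustion of $Z$ if $\Lambda$ is convex and increases fast enough. So $Z$ is Stein. ∎

## 4. The vanishing theorem

**Proposition 4.** *Let $\mathcal A$ be admissible and let $(F+\mathcal A)u=\psi$, with $u\in C_c^\infty(SU,\mathbb C^n)$.*

*(i) In the boundary case, suppose $\psi$ is admissible and, in type II, that $u$ is even. Then $u_k=0$ for all $k<0$.*

*(ii) In the closed case, suppose $\psi$ has finite degree. Then $u_k=0$ for all sufficiently negative $k$.*

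The duality argument below is of Andreotti–Vesentini type [AV].

*Proof. Step 1: an approximate extension.* By Borel's lemma there is a smooth $\tilde u$ on $SU\times[0,\infty)$ whose Taylor series at $s=0$ is $\sum_j(isV)^ju/j!$. We take it to vanish for $s\ge1$, to be supported over the same compact subset of $U$ as $u$, and to be even in type II. Put
$$\omega=\bar\partial_E\tilde u-[\psi].$$

Then $\omega(L_2)=L_2\tilde u$ vanishes to infinite order at $s=0$. The other component,
$$\omega(L_1)=(L_1+\mathcal A^s)\tilde u-\psi^s,$$
vanishes at $s=0$ and satisfies $L_2(\omega(L_1))=(L_1+\mathcal A^s)L_2\tilde u$. Since $L_2=V+i\partial_s$, it also vanishes to infinite order.

By Lemma 3, we can choose $N\ge\deg\psi$ so large that $\mathcal G=E^*\otimes\mathcal L^N$ satisfies the curvature hypothesis of (L²). Then $\omega$ is a smooth closed $(0,1)$-form with values in $\mathcal G^*=E\otimes\mathcal L^{-N}$.

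To check smoothness in the closed case, let $\zeta$ be a local holomorphic defining function of $D$. It is holomorphic on fibres and vanishes at $\mu=0$, so $\zeta/\mu$ is smooth. By (1), $\zeta^N[\psi]$ is smooth, as required.

Near $s=0$, the metric of $\mathcal G^*$ grows like a power of $1/s$, and the volume form is comparable to $s^{-3}ds\,d\mathrm{vol}_{SU}$. Hence $\omega\in L^2$.

*Step 2: solving $\bar\partial w=\omega$.* Let $a$ be a smooth compactly supported $\mathcal G$-valued $(2,1)$-form. Applying (L²) twice gives
$$a=a'+\bar\partial b,\qquad \|a'\|\le\|\bar\partial a\|,\qquad b\in L^2 .$$

Let $\chi_j=\chi(\rho_0-j)$. Since $\omega$ is supported over a compact subset of $U$, the form $\chi_j\omega$ has compact support in $Z$. By Lemma 2, $|\bar\partial\chi_j|$ is bounded uniformly in $j$. Dominated convergence gives
$$\int\omega\wedge\bar\partial b=\lim_j\int\chi_j\omega\wedge\bar\partial b=\pm\lim_j\int\bar\partial\chi_j\wedge\omega\wedge b=0 .$$
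Therefore $|\int\omega\wedge a|\le C\|\omega\|\,\|\bar\partial a\|$.

By the Hahn–Banach and Riesz theorems, there is an $L^2$ section $w$ of $\mathcal G^*$ with $\bar\partial w=\omega$. It is smooth by ellipticity.

*Step 3: boundary values.* The section $h=\tilde u-w$ satisfies $\bar\partial_Eh=[\psi]$. In particular $L_2h=0$, so
$$h(\cdot,s)=\sum_k e^{-ks}h_k$$
with $h_k$ independent of $s$. In case (i), $h$ is holomorphic on each whole fibre, so $h_k=0$ for $k<0$. In case (ii), it has a pole of order at most $N$ on each fibre, so $h_k=0$ for $k<-N$.

Since $w\in L^2$, we have $\int_0^\varepsilon\|w(\cdot,s)\|^2_{L^2(SU)}\,ds/s<\infty$. Thus $w(\cdot,s_j)\to0$ in $L^2(SU)$ along some sequence $s_j\to0$. Also $\tilde u(\cdot,s_j)\to u$. Hence $h_k=u_k$ for every $k$. ∎

**Proof of Theorem D.** Apply (ii) to the equation and to its complex conjugate. This shows that $u$ has finite degree.

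Suppose its lowest nonzero mode is $u_{-k}$, with $k\ge\max(m,1)$. The mode $-k-1$ of the equation reads
$$(F_{-1}+A_{-1})u_{-k}=0 .$$
Functions of pure mode $-1$ are the sections of a line bundle $\ell\cong TM$, of degree $\chi(M)<0$. The derivation $F_{-1}$ is a Cauchy–Riemann operator on $\ell$. So $u_{-k}$ is a nonzero holomorphic section of $\ell^k\otimes E_0$, where $E_0=(M\times\mathbb C^n,\bar\partial+A^{0,1})$.

Because $\ell$ is negative, such sections do not exist for $k$ larger than a bound depending only on $\ell$ and $E_0$. If $A=0$ or $n=1$, they do not exist for any $k\ge1$. Conjugation treats the highest mode.

The last assertion follows from transitivity of the flow [Gh] and the smooth Livšic theorem [LMM], which provides a smooth solution of $Fu=\psi$. ∎

## 5. Proof of Theorem A and Corollary B

### 5.1 A common formulation

In case (c), let $\mathcal S$ be the geodesic spray of $\nabla$, and let $B=\nabla-\nabla^g$. For a function $u$ on $TM\setminus0$ that is positively homogeneous of degree $j$, we have on $SM$
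$$\mathcal Su=(F+jc_\nabla)u,\qquad \lambda=-\langle B(v,v),iv\rangle,\quad c_\nabla=-\langle B(v,v),v\rangle .$$
So the family has type II. Multiply the unknown in the definition of $I_{\mathcal A}$ by $|\dot\gamma|^{1-m}$ and pass to arclength. This gives the unit-speed problem with attenuation $\mathcal A=A(v)+(m-1)c_\nabla$, which we use from now on in case (c).

Let $\mathcal P_j$ denote the functions, or distributions, of degree at most $j$. In case (c), require in addition that they have the parity of $j$, so that they are the symmetric $j$-tensors. Put $\mathcal P_{-1}=0$, and put $m=1$ in case (a). In all three cases,
$$P=F+\mathcal A\quad\text{maps }\mathcal P_{m-1}\text{ to }\mathcal P_m .$$
In case (c), this map is $\operatorname{Sym}(\nabla+A)$.

### 5.2 Regularity

The next lemma deals with the nonconvex boundary. It uses the standard ellipticity of normal operators, as in [FSU].

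**Lemma 5.** *Let $u$ be a compactly supported distribution on $SU$ with $Pu\in\mathcal P_m$. Then $u-q$ is smooth for some compactly supported $q\in\mathcal P_{m-1}$. Moreover, $P$ is injective on compactly supported distributions.*

*Proof.* Write $X=\eta_++\eta_-$, where $\eta_\pm$ shifts the mode by $\pm1$ and is elliptic on each mode. For $m\ge1$, consider the operator
$$q\mapsto\big((Pq)_k\big)_{k\ge-m+2},\qquad q\in\mathcal P_{m-1}.$$
It is a square system on $U$. Its principal part is triangular with diagonal entries $\eta_+$, so it is elliptic.

A parametrix with kernel supported near the diagonal gives a compactly supported $q$ such that all modes of $\psi'=P(u-q)$ are smooth, except possibly those in $J=\{-m,-m+1\}$. If $m=0$, take $q=0$.

Let $u'=u-q$ be supported over the interior of a compact set $K\subset U$. Choose a smooth $\varrho\ge0$ on the ambient surface that vanishes exactly on $K$. For $z\in SK$ put
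$$\chi(z,t)=\chi_0\Big(\int_0^t\varrho(\pi\phi_\tau z)\,d\tau\Big),$$
where $\pi$ is the base projection, and $\chi_0$ equals $1$ near $0$ and has small support.

Then $\chi(z,t)\ne0$ forces the segment $\phi_{[0,t]}z$ to stay over a fixed compact subset of $U$. By nontrapping, $|t|$ is then bounded. Also, $\partial_t\chi=0$ whenever $\pi\phi_tz\in K$.

Let $\partial_tR=R\,\mathcal A(\phi_tz)$ with $R(z,0)=\mathrm{Id}$. Integration by parts gives, over the interior of $K$,
$$T\psi':=\int_{\mathbb R}\chi R\,(\psi'\circ\phi_t)\,dt=0,\qquad u'=\int_{-\infty}^0\chi R\,(\psi'\circ\phi_t)\,dt.\tag{3}$$
The second identity holds for any compactly supported $u'$ with $\psi'=Pu'$, so it proves injectivity.

Let $T_{jk}$ be the component of $T$ from mode $k$ to mode $j$. The part of the integral with $t$ away from zero has smooth kernel. This is because $(v,t)\mapsto\pi\phi_t(x,v)$ is a local diffeomorphism there, by Lemma 1.

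The part with $t$ small has, in coordinates, the symbol
$$\iint a_{jk}(x,\theta,t)\,e^{i(\pi\phi_t(x,\theta)-x)\cdot\xi}\,dt\,d\theta,\qquad a_{jk}(x,\theta,0)=\tfrac1{2\pi}e^{i(k-j)\theta}\,\mathrm{Id}.$$
The critical points of the phase are given by $t=0$ and $\xi(v(\theta))=0$. They are nondegenerate, with signature zero and critical value zero.

By stationary phase, $T_{jk}$ is a classical pseudodifferential operator of order $-1$. Its principal symbol is a positive factor, independent of $j$ and $k$, times
$$\big(e^{i(k-j)\theta_0}+e^{i(k-j)(\theta_0+\pi)}\big)\mathrm{Id},\qquad \xi(v(\theta_0))=0 .$$
This vanishes for $|k-j|=1$, so the system $(T_{jk})_{j,k\in J}$ is elliptic. The first identity in (3) now shows that $\psi'$ is smooth. The second shows that $u'$ is smooth. ∎

### 5.3 Proof of Theorem A

On the interior of $SM$, solve $Pu=\psi$ along each orbit segment, with zero initial value at the boundary. Extend $u$ by zero. It is bounded and measurable.

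The orbits that are somewhere tangent to $\partial M$ form a null set, since they are the flow-out of a one-dimensional set. Along every other orbit, $u$ is locally Lipschitz, because $I_{\mathcal A}\psi=0$. Fubini's theorem in flow boxes gives
$$Pu=1_M\psi\quad\text{in }\mathcal D'(SU).$$
In case (c), $P$ reverses parity, so injectivity shows that $u$ has the parity of $m-1$.

Take $q$ from Lemma 5. Then $u'=u-q$ is smooth and compactly supported, and $\psi'=Pu'\in\mathcal P_m$.

We shift degrees as in [PSU2]. Since $U'$ is noncompact, there is a smooth function $\zeta$ on $SU'$ of pure mode $-1$ with $|\zeta|=1$. We have
$$(F+\mathcal A')(\zeta^{1-m}u')=\zeta^{1-m}\psi',\qquad \mathcal A'=\mathcal A+(m-1)\zeta^{-1}F\zeta .$$
The right side $\zeta^{1-m}\psi'$ is admissible. So is $\mathcal A'$:

- In case (a), $\mathcal A'=\mathcal A$.
- In case (b), $F\zeta$ has no modes below $-2$.
- In case (c), $\mathcal A'=A+(m-1)\zeta^{-1}\mathcal S\zeta$, where $\zeta$ is viewed as a 1-form. The quadratic form $\mathcal S\zeta$ has modes $-2,0,2$, so $\mathcal A'$ has modes $-1,1,3$. Also, $\zeta^{1-m}u'$ is even.

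Proposition 4(i) gives $u'_k=0$ for $k<1-m$. The conjugate equation gives $u'_k=0$ for $k>m-1$. Hence $u\in\mathcal P_{m-1}$. This finishes the case $m=0$.

For $m\ge1$, the operator $\mathcal D=P|_{\mathcal P_{m-1}}$ has injective principal symbol, namely multiplication by $i\xi(v)$. Since $\mathcal Du\in L^2$, we get $u\in H^1$. As $u$ is supported over $M$, its restriction $p$ lies in $H^1_0(M)$.

It solves the strongly elliptic system $\mathcal D^*\mathcal Dp=\mathcal D^*\psi$. By regularity for the Dirichlet problem, $p$ is smooth up to $\partial M$ and vanishes there. ∎

### 5.4 Proof of Corollary B

We use the usual pseudolinearization [PSU1]. Suppose $(A_1,\Phi_1)$ and $(A_2,\Phi_2)$ have the same parallel transport. Along a curve, let $\dot U_j+\mathcal A_jU_j=0$ with $U_j(0)=\mathrm{Id}$. Then $w=U_1U_2^{-1}-\mathrm{Id}$ vanishes at both ends and satisfies
$$\dot w+\mathcal A_1w-w\mathcal A_2=\mathcal A_2-\mathcal A_1 .$$

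Apply Theorem A on $\mathbb C^{n\times n}$ with $m=1$. It gives $G=\mathrm{Id}+p$ with
$$dG+A_1G=GA_2,\qquad \Phi_1G=G\Phi_2,\qquad G|_{\partial M}=\mathrm{Id}.$$
The first equation, restricted to paths from the boundary, shows that $G$ is invertible. ∎

## 6. Proof of Theorem C

We take a function modelled on Boman's example for weighted Radon transforms [Bo]. Its attenuated integrals over lines are extremely small, and we bend each line so that its integral vanishes.

Fix a nonzero real $b\in C_c^\infty((\frac12,1))$. For $x\in\mathbb C$ put
$$f(x)=\sum_{j\ge1}4^{-j^2}\,b\big(2^j(1-|x|)\big)\,e^{i4^j\arg x}.$$
The terms have disjoint supports. The function $f$ is smooth and supported in the closed unit disc. Let $N=2\cdot4^K$, with $K$ a large integer.

Parametrize oriented lines by $x=(t+ip)e^{i\theta}$, and write $f_\theta(t,p)=f(x)$. For $|p|<1$ define $k\geq0$, $\varepsilon$ and $\Lambda$ by
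$$2^{-k-1}<1-|p|\le2^{-k},\qquad \varepsilon=4^{-k^2},\qquad\Lambda=N+(1-|p|)^{-1}.$$
Call a function *tame* if it and each of its derivatives are bounded by some power of $\Lambda$. Call it *negligible* if they are all $O(\Lambda^{-l})$ for every $l$. All constants are independent of $N,\theta,p$.

Set
$$e(t)=e^{iNt}\partial_pf_\theta,\qquad I=\int e^{iNt}f_\theta\,dt,\qquad S=\int|e|^2dt,\qquad B=\int e^2dt .$$

**Step 1: size estimates.** The line meets only the annuli with $j\ge k$, and it crosses the annulus $j=k+1$. On the support of that term, $t^2\ge c2^{-k}$ and
$$|e|\ge4^{-j^2}4^j\,\big|b(2^j(1-|x|))\big|\,|t|.$$
It follows that
$$S\ge c\,\varepsilon^22^{-6k}.\tag{4}$$
On the region $1-|x|\le2^{1-k}$, only terms with $j\ge k-1$ occur. So there
$$|\partial^\alpha f|\le C_\alpha\,\varepsilon\,2^{C_\alpha k}.\tag{5}$$
In particular, $S^{-1/2}e$ is tame.

**Step 2: $S^{-1/2}I$ and $B/S$ are negligible.** For $|p|\le0.9$, the number $\Lambda$ is comparable to $N$. The claim then follows from (4) and the rapid decay of Fourier transforms of smooth compactly supported functions.

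For $|p|\ge0.9$, the $j$-th terms of $I$ and $B$ have phases $\Theta$ and $2\Theta$, where
$$\Theta=Nt+4^j\arg x,\qquad \partial_t\Theta=N-4^jp/|x|^2 .$$
On the support, $0.9\le|p|/|x|^2\le1/0.9$. The ratio $4^j/N$ is either at most $\frac12$ or at least $2$. Hence $|\partial_t\Theta|\ge c(N+4^j)$.

Higher derivatives of $\Theta$ are $O(4^j)$, and each $t$-derivative of the amplitude costs a factor $O(2^j)$. So each integration by parts gains a factor $(N+4^j)^{-1/2}$. Derivatives in $(\theta,p)$ cost only fixed powers of $4^j$.

Summing over $j\ge k$ bounds all derivatives of $I$ by $O(\varepsilon\Lambda^{-l})$, and those of $B$ by $O(\varepsilon^2\Lambda^{-l})$, for every $l$. The claim follows from (4) and (5).

**Step 3: bending a line.** For $a\in\mathbb C$ put
$$w(t)=S^{-1/2}\operatorname{Re}\big(a\,\overline{e(t)}\big),\qquad \ell(t)=t+\int_{-\infty}^t\big(\sqrt{1+w'^2}-1\big)\,d\tau .$$
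Thus $\ell$ is an arclength parameter on the curve $(t+i(p+w(t)))e^{i\theta}$. Its normalized attenuated integral is
$$\mathcal I(\theta,p,a)=S^{-1/2}\int f_\theta(t,p+w)\,e^{iN\ell}\,\ell'\,dt .$$

For $|a|\le\Lambda^{-C_0}$ with $C_0$ large, we have $|w|\le1-|p|$. So (5) applies along the curve, and $\mathcal I$ is tame. Since $\ell(t)-t$ is of second order in $a$,
$$\mathcal I|_{a=0}=S^{-1/2}I,\qquad d_a\mathcal I|_{a=0}(\dot a)=\frac{\dot a}2+\frac{B}{2S}\,\overline{\dot a}.$$

Fix $C_1$ large, and then take $N$ large. By Step 2, the map $a\mapsto a-2\mathcal I$ sends the disc $|a|\le\Lambda^{-C_1}$ into its interior and has Lipschitz constant at most $\frac12$. So $\mathcal I$ has a unique zero $a(\theta,p)$ in this disc. It is smooth by the implicit function theorem, and it is $O(\Lambda^{-l})$ for every $l$.

By tameness and Step 2, every partial derivative $\partial^\alpha_{\theta,p}\mathcal I$ at this zero is $O(\Lambda^{-l})$ for every $l$. Differentiating the equation $\mathcal I=0$ shows inductively that $a(\theta,p)$ is negligible.

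The resulting function $w(\theta,p,t)$ is therefore negligible, and it vanishes for $t^2+p^2\ge1$. Extended by zero to $|p|\ge1$, it is smooth. It tends to zero in $C^\infty$ as $N\to\infty$.

**Step 4: the family of curves.** Consider the map of $\mathbb C\times S^1$ given by
$$\Psi:\big((t+ip)e^{i\theta},\theta\big)\longmapsto\big((t+i(p+w))e^{i\theta},\ \theta+\arctan w'\big).$$
It is the identity outside the unit disc, and it tends to the identity in $C^\infty$. So it is a diffeomorphism for large $N$. Define $\lambda$ by
$$\lambda\circ\Psi=w''(1+w'^2)^{-3/2}.$$
The bent lines are exactly the $\lambda$-geodesics. The function $\lambda$ vanishes outside the unit disc and tends to zero in $C^\infty$.

The disc of radius $2$ is nontrapping and strictly convex for these curves. The function $y=5-|x|^2$ has $\mathcal Jy=-2$ when $\lambda=0$, and hence $\mathcal Jy<0$ for large $N$. By Lemma 1 there are no conjugate points. By construction, $I_{iN}f=0$.

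The function $f$ is not a gauge term. Indeed, $f=iNh$, $dh=0$ and $h|_{\partial M}=0$ would force $f=0$. This disproves Conjectures 2 and 3 of [JKR], which assert injectivity up to gauge for general and for unitary attenuations.

Finally, with zero connection, the Higgs fields
$$\begin{pmatrix}iN&f\\0&0\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}iN&0\\0&0\end{pmatrix}$$
have the same parallel transport. A gauge relating them would be constant, and hence the identity. This disproves Conjecture 1, the corresponding nonlinear statement. ∎
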